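\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[margin=24mm]{geometry}
\usepackage[hidelinks]{hyperref}
\newcommand{\OO}{\mathcal O}\newcommand{\II}{\mathcal I}
\newcommand{\MM}{\mathcal M}\newcommand{\CC}{\mathcal C}
\newcommand{\YY}{\mathcal Y}\newcommand{\LL}{\mathcal L}
\newcommand{\PP}{\mathbf P}\newcommand{\AAA}{\mathbf A}
\newcommand{\C}{\mathbf C}\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\outw}{out}\DeclareMathOperator{\inw}{in}
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{lettertheorem}{Theorem}
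\renewcommand{\thelettertheorem}{\Alph{lettertheorem}}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{example}[lemma]{Example}

\title{The Severi problem for space curves\\ with general plane section}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the smooth connected curves of degree $d$ and genus $g$ in
complex $\PP^3$ with $H^1(N_C(-1))=0$ form an irreducible family. Thus
exactly one component of the Hilbert scheme parametrizes curves whose
plane section is a general set of points, for every genus up to the sharp
bound $G(d)\sim\frac{2\sqrt2}{3}d^{3/2}$. This is an analogue for space
curves of Harris's theorem on Severi varieties, and it defines a
principal component far outside the Brill--Noether range. We obtain the
same result for curves on the $\PP^1$-bundles $\PP(\OO\oplus\OO(e))$ over
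$\PP^2$, and deduce that their Hartshorne--Serre extensions lie on a
single generically smooth component of a moduli space of stable rank-two
sheaves. The proof degenerates every component to a general arrangement
of lines carrying an acyclic integral flow, and then connects all such
flows.
\end{abstract}

\section{Introduction}
Let $H_{d,g}$ be the Hilbert scheme of smooth connected curves of degree
$d$ and genus $g$ in complex $\PP^3$, and let $H\subset\PP^3$ be a plane.
We say that a component of $H_{d,g}$ has \emph{general plane section} if
the map $C\mapsto C\cap H$ from that component to $\Sym^dH$ is dominant.
These are the components that meet the open set
\[
V_{d,g}=\{[C]\in H_{d,g}:H^1(C,N_C(-1))=0\},
\]
where $N_C$ is the normal bundle. They are generically smooth of the
expected dimension $4d$.

Theorem~\ref{thm:A} shows that there is never more than one such
component. Hence any two smooth connected space curves with
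$H^1(N_C(-1))=0$ and the same degree and genus can be deformed into one
another. The genus is allowed to grow like $d^{3/2}$.

For plane curves, Harris \cite{Harris} solved Severi's problem by proving
that the integral curves of given degree and geometric genus form an
irreducible family. In $\PP^3$, Ein \cite{Ein} proved that $H_{d,g}$ is
irreducible for $d\ge g+3$, and Brill--Noether theory distinguishes one
component when $4d\ge3g+12$. In both cases $g$ is at most linear in $d$.
In general $H_{d,g}$ has nonreduced components \cite{Mumford}, and the
number of its components has no polynomial bound \cite{EHM}.
Ellingsrud \cite{Ellingsrud} proved irreducibility for arithmetically
Cohen--Macaulay curves with fixed Hilbert function; among curves with
general plane section, this treats the largest genus.

The vanishing of $H^1(N_C(-1))$ and $H^1(N_C(-2))$ was studied by
Ellingsrud and Hirschowitz \cite{EH} and by Perrin \cite{Perrin}. Curves
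with prescribed plane section were constructed by Chiantini and Orecchia
\cite{CO} and by Ballico and Migliore \cite{BM}. Larson \cite{Larson}
showed that the Brill--Noether component has general plane section
unless $(d,g)=(6,4)$. These results produce curves with general section
on particular components. Whether two constructions lead to the same
component is a separate difficulty, which arises for instance in
\cite{BEF}. Our subject is this uniqueness question.

The same question occurs for rank-two sheaves, through the
Hartshorne--Serre correspondence \cite{Hartshorne}. Costa and Mac\'ias
Tarr\'io \cite{CM} construct moduli components from curves on ruled
threefolds over $\PP^2$. Sun \cite{Sun}, whose paper was our starting
point, does so on $\PP^1$-bundles over K3 surfaces, using curves that lie
over members of one linear system on the base. To allow curves of
arbitrary class and genus, one needs an irreducibility theorem for curves
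on the threefold.

We therefore ask whether $V_{d,g}$ is irreducible, whether the answer
extends to $\PP^1$-bundles, and what it implies for Serre families.
Theorems~\ref{thm:A}--\ref{thm:C} answer these questions, with base
$\PP^2$ in the last two. Put
\[
G(d)=\sum_{j\ge1}\max\Bigl\{0,\ d-\binom{j+2}{2}\Bigr\}.
\]

\begin{lettertheorem}\label{thm:A}
For $d\ge1$ and $0\le g\le G(d)$, the scheme $V_{d,g}$ is nonempty,
smooth and irreducible of dimension $4d$. For $g>G(d)$ it is empty. Thus
$H_{d,g}$ has exactly one component with general plane section if
$g\le G(d)$, and none otherwise.
\end{lettertheorem}

The new assertion is irreducibility. The bound on $g$ comes from
Castelnuovo's argument, and for existence compare \cite{CO,BM}; we include
proofs of both. As a consequence, monodromy acts transitively on the
curves of degree $d$ and genus $g$ that meet a smooth quadric in $2d$
given general points (Corollary~\ref{cor:quadric}). The condition
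$H^1(N_C(-1))=0$ cannot be weakened to $H^1(N_C)=0$
(Example~\ref{ex:sharp}).

For the second question, fix integers $e,b,g\ge0$ and $d\ge1$ with
$e+b\ge1$. Let $\pi:X=\PP(\OO\oplus\OO(e))\to\PP^2$ be the bundle of
quotients, $\zeta$ its tautological class, $A$ the pullback of a line,
and $S_\infty\in|\zeta-eA|$ a section. Let $V\subset\Hilb(X)$ be the open
subscheme of smooth connected curves $C$ of genus $g$ with
\[
C\cdot A=d,\qquad C\cdot S_\infty=b,\qquad H^1(C,N_C(-A))=0.
\]
A \emph{chord} is a pair of integers $(i,k)$ with $1\le i$ and
$i+2\le k\le d$. It \emph{crosses} $r$ if $i\le r<k$. A set of chords is
\emph{feasible} if, for $1\le r<d$, at most $er+b-1$ of its elements
cross $r$. Let $G_{e,b}(d)$ be the largest size of a feasible set.

\begin{lettertheorem}\label{thm:B}
The scheme $V$ is nonempty if and only if $g\le G_{e,b}(d)$. In that case
it is smooth and irreducible of dimension $(e+3)d+2b$.
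\end{lettertheorem}

Theorem~\ref{thm:B} follows from Propositions~\ref{prop:transport},
\ref{prop:degeneration}, \ref{prop:diagrams} and~\ref{prop:existence}.
Theorem~\ref{thm:A} is deduced from the case $e=1$, $b=0$, in which $X$
is the blow-up of $\PP^3$ at a point. The third question is then answered
by the method of \cite{Sun}.

\begin{lettertheorem}\label{thm:C}
Assume $g\le G_{e,b}(d)$. Let $n$ be an integer with $2nd>ed+b$, and let
$L$ be a rational polarization with
$2nAL^2<\zeta L^2<2(n+1)AL^2$. The middle term of every nonsplit
extension
\[
0\to\OO_X(nA)\to F\to\II_C(\zeta-nA)\to0,\qquad [C]\in V,
\]
is reflexive and $L$-slope stable. All these sheaves are smooth points of
the moduli space of stable sheaves, and they form a dense subset of one
irreducible component, of dimension $(2n+e+6)d+3b+g-2$.
\end{lettertheorem}

The main step is a dimension count. We fix the projections to $\PP^2$ of
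the $d$ points of $C\cap A$, and let their fiber coordinates tend to zero
at $d$ different rates. A contracting torus action guarantees that a limit
family exists and has full dimension. The different rates force the
projected curve to break into $d$ lines, and the dimension then forces
these lines to be general. The limit is recorded by a graph with an
acyclic flow, and the rest of the proof compares these graphs.

Our graphs are a variant of the floor diagrams of Brugall\'e and Mikhalkin
\cite{BrM}; for $e=1$, $b=0$ their weights form Tesler matrices
\cite{Haglund}. Degeneration followed by wall-crossing was used for plane
Severi varieties by Christ, He and Tyomkin \cite{CHT}. The binomial
equations of Section~\ref{sec:local} are a case of the local description
of double ramification loci \cite{Holmes,HS}, and we prove the case we
need. The argument uses lines and dilations in the base, so it does not
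cover K3 surfaces. We also do not claim that the family of curves with one
\emph{fixed} general plane section is irreducible.

Section~\ref{sec:setup} translates the problem into one about marked plane
curves. Section~\ref{sec:local} gives local equations near curves with
rational components, and Section~\ref{sec:degeneration} degenerates an
arbitrary component to a line arrangement. Section~\ref{sec:diagrams}
contains the combinatorics. Theorems~\ref{thm:A} and~\ref{thm:B} are
proved in Section~\ref{sec:principal}, and Theorem~\ref{thm:C} in
Section~\ref{sec:serre}.

\section{Notation and preliminaries}\label{sec:setup}
We work over $\C$, keep the integers $e,b,d,g$ fixed, and put $a=ed+b$.
Choose a section $S_0\in|\zeta|$ disjoint from $S_\infty$. Then
$X\setminus S_\infty$ is the total space of $\OO_{\PP^2}(e)$, with zero
section $S_0$. We write its points as $[u:v:t:x]$, where $x$ has weight
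$e$. Let $\ell=(t=0)\subset\PP^2$ and $\AAA^2=\PP^2\setminus\ell$. From
now on $A$ also denotes the surface $\pi^{-1}(\ell)$. One has
$-K_X=3A+S_0+S_\infty$.

We first recall the relation between general sections and the normal
bundle; compare \cite{Perrin,Larson}.

\begin{lemma}\label{lem:evaluation}
Let $D$ be a smooth member of a base-point-free linear system on a smooth
projective threefold. Let $C$ be a smooth connected curve meeting $D$
transversally in a nonempty set $R$. Then $H^0(N_C)\to N_C|_R$ is
surjective if and only if $H^1(N_C(-D))=0$. In that case the Hilbert
scheme is smooth at $[C]$, and so is the morphism $C'\mapsto C'\cap D$ to
$\Sym^{|R|}D$.
\end{lemma}
\begin{proof}
Consider the sequences
\[
0\to N_C((j-1)D)\to N_C(jD)\to N_C(jD)|_R\to0\qquad(j\ge0).
\]
If $H^1(N_C(-D))=0$, the case $j=0$ gives the surjectivity and also
$H^1(N_C)=0$. The restriction map is the differential of
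$C'\mapsto C'\cap D$, so both smoothness statements follow.

Conversely, suppose that restriction is surjective for $j=0$. Multiplying
by powers of a section of $\OO(D)$ with no zero on $R$ gives surjectivity
for all $j\ge0$. Hence $H^1(N_C(-D))$ injects into $H^1(N_C(jD))$, which
vanishes for large $j$.
\end{proof}

Fix a Hilbert polynomial and apply generic smoothness to the pieces of a
smooth stratification of the Hilbert scheme. It follows that, for general
$R$, every smooth connected curve with $C\cap D=R$ satisfies the
conditions of the lemma.

For $[C]\in V$, the inclusion $N_C(-A)\subset N_C$ given by a general line
shows that $H^1(N_C)=0$. Thus $V$ is smooth of pure dimension
\begin{equation}\label{eq:dimV}
\chi(N_C)=-K_X\cdot C=3d+a+b.
\end{equation}
The connected group $\mathrm{GL}_3$ acts on $X$ and preserves each
component of $V$. Every component therefore contains curves transversal
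to $A$, and dominates $\Sym^dA$ by Lemma~\ref{lem:evaluation}. The same
arguments apply to $V_{d,g}$ and a plane. They justify the description of
the components with general plane section given in the introduction.

A curve $C\not\subset S_0\cup S_\infty$ is determined by the map
$\varphi=\pi|_C$ and the rational section $x$ of $\varphi^*\OO(e)$. We
record $x$ by its zeros and poles.

\begin{definition}\label{def:M}
Let $\MM$ be the moduli space of tuples $y=(C,\varphi,Z,P)$ such that
\begin{enumerate}[label=\textup{(\alph*)}]
\item $C$ is a connected nodal curve of arithmetic genus $g$;
\item $\varphi:C\to\PP^2$ is a partial normalization of a reduced nodal
plane curve of degree $d$;
\item $Z$ and $P$ are disjoint sets of $a$ and $b$ smooth points of $C$.
\end{enumerate}
Let $\Sigma\subset\MM$ be the reduced locally closed subset where $C$ is
smooth and $\OO_C(Z-P)\simeq\varphi^*\OO(e)$.
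\end{definition}

These tuples have no automorphisms. They form an open subset of the space
of stable maps with unordered markings \cite{FP}, so $\MM$ carries a
universal curve $p:\CC\to\MM$. Deformations of $\varphi$ are controlled by
its normal bundle $\omega_C\otimes\varphi^*\OO(3)$. The subsheaf of
sections vanishing at the nodes is the direct image of
$\omega_{\widetilde C}(3)$ from the normalization $\widetilde C$, and has
no first cohomology. Hence $\MM$ is smooth, and the smoothing parameters
of the nodes of $C$ are part of a system of local coordinates.

Let $V^\circ\subset V$ be the open set of curves that are transversal to
$S_0\cup S_\infty$ and for which $\pi|_C$ is the normalization of a nodal
plane curve. The pairs $(y,x)$, with $y\in\Sigma$ and $x$ a rational
section of $\varphi^*\OO(e)$ with divisor $Z-P$, form a $\C^*$-torsor over
$\Sigma$. The set $V^\circ$ is an invariant open subset of this torsor.
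Thus a component $B$ of $V$ that meets $V^\circ$ determines an irreducible
component $\Sigma_B$ of $\Sigma$, and
\begin{equation}\label{eq:injective}
\Sigma_B=\Sigma_{B'}\quad\Longrightarrow\quad B=B'.
\end{equation}

\section{Local equations and flows}\label{sec:local}
In this section neighborhoods and closures refer to the complex topology.
Fix $y=(C,\varphi,Z,P)\in\MM$ such that all components $C_i$ of $C$ are
smooth and rational. Let $\Gamma$ be the dual graph of $C$ and $E(\Gamma)$
its set of edges. Let $d_i$ be the degree of $\varphi$ on $C_i$, and let
$a_i$ and $b_i$ be the numbers of points of $Z$ and $P$ on $C_i$.

\subsection{Winding numbers and binomial equations}
A \emph{flow} is an integer function $w$ on the oriented edges of $\Gamma$
that changes sign when an edge is reversed and satisfies
\begin{equation}\label{eq:flow}
\sum_{\eps\text{ starting at }i}w(\eps)=ed_i+b_i-a_i
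\qquad\text{for every vertex }i.
\end{equation}
It is \emph{admissible} if it is nowhere zero and the orientation for
which $w>0$ has no directed cycle. We then use that orientation, and call
$w(\eps)$ the \emph{weight} of $\eps$.

Let $U$ be a small neighborhood of $y$. For an edge $\eps$ from $i$ to
$j$, choose a neighborhood of the corresponding node in $\CC|_U$ of the
form
\[
N_\eps=\{(\xi,\eta,y'):|\xi|,|\eta|<1,\ y'\in U,\
\xi\eta=\tau_\eps(y')\},
\]
with $\xi$ a coordinate on $C_i$ and $\eta$ a coordinate on $C_j$. We take
these \emph{necks} disjoint from each other and from the markings, and
trivialize $\varphi^*\OO(e)$ on each of them. Removing the sets
$|\xi|,|\eta|\le\frac12$ from $\CC|_U$ leaves one open set $\CC_i$ for
each vertex. Its fibers over $U$ are spheres with holes. The only
overlaps in the cover $\{\CC_i,N_\eps\}$ are the \emph{collars}
$|\xi|>\frac12$ and $|\eta|>\frac12$.

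Let $y'\in\Sigma\cap U$, and let $x$ be a section with divisor $Z-P$ on
the corresponding curve. Define $w(\eps)$ as the winding number of $x$
along the circle $|\xi|=\frac34$. By the argument principle on the fibers
of $\CC_i$, this function $w$ is a flow. It is locally constant in $y'$.
Thus $\Sigma\cap U$ is a disjoint union of open subsets $\Sigma_w$ indexed
by flows. Their germs at $y$ do not depend on the choices made.

\begin{lemma}\label{lem:binomial}
Let $w$ be a flow, and choose an orientation of each edge. After
shrinking $U$, there are meromorphic sections $x_i$ of $\varphi^*\OO(e)$
on $\CC_i$ with divisor $Z-P$, and holomorphic units $\kappa_\eps$ on $U$,
with the following property. A point $y'\in U$ with all $\tau_\eps\ne0$
lies in $\Sigma_w$ if and only if there are $\rho_i\in\C^*$ such that, at
$y'$,
\begin{equation}\label{eq:binomial}
\tau_\eps^{w(\eps)}=\kappa_\eps\,\rho_j/\rho_i
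\qquad\text{for every edge $\eps$ from $i$ to $j$.}
\end{equation}
The sections $x$ with divisor $Z-P$ on the fiber over $y'$ then correspond
to the solutions $(\rho_i)$, with $x=\rho_ix_i$ on $\CC_i$.
\end{lemma}
\begin{proof}
Define a line bundle $\LL$ on $\CC|_U$ by gluing. A section of $\LL$
consists of sections $x_i$ of $\varphi^*\OO(e)(P-Z)$ on $\CC_i$ and
functions $h_\eps$ on $N_\eps$, with $x_i=\xi^{w(\eps)}h_\eps$ and
$x_j=\eta^{-w(\eps)}h_\eps$ on the two collars of $\eps$. By
\eqref{eq:flow}, $\LL$ has degree zero on every $C_i$. The exponential
sequence gives an exact sequence
\[
(R^1p_*\OO_\CC)_y\to(R^1p_*\OO_\CC^*)_y\to H^2(C,\Z),
\]
so the germ of $\LL$ comes from $(R^1p_*\OO_\CC)_y$.

Since the $C_i$ are rational, $H^1(C,\OO_C)=H^1(\Gamma,\C)$. This space is
spanned by the \v Cech cocycles equal to $1$ on the $\eta$-collar of one
edge and to $0$ on all other collars. By base change and Nakayama's lemma,
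the same cocycles generate $(R^1p_*\OO_\CC)_y$ over $\OO_{U,y}$. Hence,
after shrinking $U$, the bundle $\LL$ becomes trivial when its gluing maps
on the $\eta$-collars are multiplied by suitable units on $U$. A
trivializing section gives sections $x_i$ as in the statement, and units
$h_\eps$ on $N_\eps$ and $\kappa_\eps$ on $U$, such that
\[
x_i=\xi^{w(\eps)}h_\eps,\qquad x_j=\kappa_\eps\,\eta^{-w(\eps)}h_\eps
\]
on the respective collars.

On a smooth fiber $\xi\eta=\tau_\eps\neq0$. If \eqref{eq:binomial} holds,
the sections $\rho_ix_i$ and $\rho_i\xi^{w(\eps)}h_\eps$ therefore glue to
a section with divisor $Z-P$ and winding numbers $w$.

Conversely, let $x$ be such a section. The functions $x/x_i$ and
$x/(\xi^{w(\eps)}h_\eps)$ on the fiber are holomorphic units, and they
differ by constant factors on the collars. Their logarithmic
differentials glue to a holomorphic one-form whose period around every
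neck is zero. The necks outside a spanning tree of $\Gamma$ give $g$
disjoint independent cycles, so this form vanishes by Riemann's bilinear
relations. Thus all these functions are constant, and the constants
$\rho_i=x/x_i$ satisfy \eqref{eq:binomial}.
\end{proof}

Suppose now that $w$ is admissible. We replace the coordinate $\tau_\eps$
by $\tau_\eps\kappa_\eps^{-1/w(\eps)}$, and take $U$ to be the product of
a polydisc $\{|\tau_\eps|<\delta\}$ with a polydisc in the remaining
coordinates. Lemma~\ref{lem:binomial} then reads
\begin{equation}\label{eq:toric}
\Sigma_w=\{y'\in U:\tau(y')\in K\},\qquad
K=\{\tau\in(\C^*)^{E(\Gamma)}:\tau_\eps^{w(\eps)}=\rho_j/\rho_i
\text{ for some }(\rho_i)\}.
\end{equation}
Since $K$ is an algebraic subgroup, $\Sigma_w$ is a manifold. We call its
connected components \emph{sheets}. A sheet is a connected open subset of
the smooth locus of $\Sigma$. It therefore lies in one irreducible
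component of $\Sigma$ and meets no other.

\begin{lemma}\label{lem:sheets}
Let $w$ be admissible.
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is at least one sheet. There is exactly one if all weights
equal $1$.
\item The closure of every sheet contains the locus $\tau=0$ in $U$.
\item Suppose that contracting an edge $\eps_0$ creates no directed cycle.
Then the closure of every sheet contains a point of $U$ with
$\tau_{\eps_0}\ne0$ and $\tau_\eps=0$ for all $\eps\ne\eps_0$.
\end{enumerate}
\end{lemma}
\begin{proof}
The group $K$ is the product of its maximal compact subgroup $K_c$ and the
group of elements
\[
\tau(r)=\bigl(\exp((r_i-r_j)/w(\eps))\bigr)_{\eps:i\to j},
\qquad r_i\in\R.
\]
The inequalities $|\tau_\eps|<\delta$ define a convex set of vectors $r$.
This set is nonempty, because acyclicity allows us to choose $r$ strictly
increasing along all edges and to multiply it by a large number. The
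sheets thus correspond to the components of $K_c$. If all weights are
$1$, then $K$ is the image of a torus and is connected. This proves (i).

For $r$ strictly increasing along edges and $c\ge0$, multiplication by
$\tau(cr)$ preserves each sheet. Letting $c\to\infty$ gives (ii). For
(iii), use instead a vector $r$ that takes equal values at the ends of
$\eps_0$ and is strictly increasing along all other edges.
\end{proof}

\subsection{Diagrams}
The \emph{type} of a pair $(y,w)$, with $w$ admissible, is the oriented
weighted graph $\Gamma$ together with the numbers $d_i,a_i,b_i$. We need
types in which all components are lines, and types with a single conic.

\begin{definition}\label{def:diagram}
A \emph{diagram} is a connected simple graph with $d$ vertices and $g+d-1$
edges, together with an acyclic orientation, positive integer weights on
the edges, and integers $a_i,b_i\ge0$ with sums $a,b$, such that
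\begin{equation}\label{eq:balance}
\outw(i)-\inw(i)=e+b_i-a_i\qquad\text{for every vertex }i.
\end{equation}
Here $\outw(i)$ and $\inw(i)$ are the total weights of the edges leaving
and entering $i$. We put $d_i=1$, and say that $i$ carries $a_i$ zeros and
$b_i$ poles.

An edge $i\to j$ is \emph{contractible} if there is no other directed path
from $i$ to $j$. Contracting it, and adding the numbers $d_\bullet$,
$a_\bullet$, $b_\bullet$ at its two ends, gives an acyclic weighted graph
called a \emph{contraction} of the diagram. Two diagrams are
\emph{neighbors} if they have isomorphic contractions. \emph{Equivalence}
of diagrams is the equivalence relation generated by this.
\end{definition}

Every diagram is the type of some $(y,w)$: take $d$ general lines, keep
the nodes prescribed by the edges, normalize the other nodes, and add
marked points. An irreducible component $\Sigma'$ of $\Sigma$ is said to
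\emph{reach} $(y,w)$ if $y$ lies in the closure of $\Sigma'\cap\Sigma_w$.
By Lemma~\ref{lem:sheets}(ii), this holds exactly when $\Sigma'$ contains
a sheet.

\begin{lemma}\label{lem:type}
Let $\theta$ be a diagram or a contraction of one. If $\Sigma'$ reaches
one pair of type $\theta$, then it reaches every pair of type $\theta$.
\end{lemma}
\begin{proof}
Consider the space of points $y\in\MM$ with smooth rational components,
together with an identification of the dual graph with the graph of
$\theta$ that respects $d_i,a_i,b_i$. By \eqref{eq:toric} and
Lemma~\ref{lem:sheets}(ii), being reached by $\Sigma'$ is a locally
constant property on this space. It suffices to show that the space is
irreducible.

For a diagram, it is an open subset of the space of $d$ labeled lines with
marked points. For a contraction, first choose a smooth conic. Every other
vertex is joined to the conic by $k\le2$ edges. For that vertex choose a
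line and an ordered $k$-tuple of distinct points where it meets the conic.
For each $k$ these choices form an irreducible surface. Finally choose the
marked points. The remaining conditions are open, so the space is again
irreducible.
\end{proof}

We may therefore speak of the types reached by $\Sigma'$.

\begin{proposition}\label{prop:transport}
An irreducible component of $\Sigma$ that reaches a diagram reaches all
equivalent diagrams. A diagram with all weights equal to $1$ is reached by
only one irreducible component.
\end{proposition}
\begin{proof}
Let $\theta'$ be the contraction of a diagram $\theta$ along $\eps_0$. We
show that $\Sigma'$ reaches $\theta$ if and only if it reaches $\theta'$.

Take $(y,w)$ of type $\theta$ and $U$ as in \eqref{eq:toric}. Let
$y'\in U$ have $\tau_{\eps_0}\ne0$ and all other $\tau_\eps=0$. If $w'$ is
the restriction of $w$ to the remaining edges, then $(y',w')$ has type
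$\theta'$. By \eqref{eq:flow}, the winding number at $\eps_0$ is determined
by the others. Hence $\Sigma_{w'}$ and $\Sigma_w$ agree near $y'$.

If $\Sigma'$ reaches $\theta$, it contains a sheet of $\Sigma_w$, and
reaches some such $(y',w')$ by Lemma~\ref{lem:sheets}(iii). If $\Sigma'$
reaches $\theta'$, it reaches $(y',w')$ by Lemma~\ref{lem:type}. It then
meets $\Sigma_w$, so it contains a sheet and reaches $\theta$. This proves
the first assertion. The second follows from Lemmas~\ref{lem:sheets}(i)
and~\ref{lem:type}.
\end{proof}

\section{Degeneration to line arrangements}\label{sec:degeneration}
Fix an irreducible component $B$ of $V$. We construct a limit family of
marked plane curves from $B$, show that its members are unions of lines,
and then compare dimensions.

For distinct $m_1,\dots,m_d\in\C$ put $p_i=[1:m_i:0]\in\ell$. For
$\lambda\in(\C^*)^d$ put
\[
R(\lambda)=\{[1:m_i:0:\lambda_i]:1\le i\le d\}\subset A.
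\]
Since $B$ dominates $\Sym^dA$, we can choose the $m_i$ and
$\mu\in(\C^*)^d$ so that $R(\mu)=C\cap A$ for some $[C]\in B$. Set
\[
\lambda(s)=(\mu_1s,\ \mu_2s^2,\ \dots,\ \mu_ds^d),\qquad s\in\C^*.
\]
By Lemma~\ref{lem:evaluation} and \eqref{eq:dimV}, the pairs
$(s,[C])\in\C^*\times B$ with $C\cap A=R(\lambda(s))$ form a nonempty
scheme that is smooth over $\C^*$ of relative dimension
\[
N=d+a+b.
\]
Ordering the zeros and the poles of $x$, counted with multiplicity, gives
a finite surjective cover of this scheme. Let $\mathcal B$ be an
irreducible component of the cover that has dimension $N+1$ and dominates
$\C^*$.

For a point of $\mathcal B$, the points of $C\cap A$ have distinct images
$p_i$. Hence $\pi$ maps $C$ birationally onto a plane curve of degree $d$.
Its affine equation can be written uniquely as
\[
f(u,v)=\prod_{i=1}^d(v-m_iu)+\text{terms of degree}<d.
\]
The zeros and poles of $x$ lie over $\AAA^2$. Let $\mathcal P$ be the
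affine space of all polynomials of this form, and put
$\YY=\mathcal P\times(\AAA^2)^{a+b}$. We obtain a morphism
\[
\mathcal B\longrightarrow\YY\times\AAA^1
\]
that records $f$, the images of the zeros and poles, and $s$. Let $W$ be
the closure of its image, and let $W_0\subset\YY$ be the fiber of $W$ over
$s=0$.

\begin{lemma}\label{lem:cone}
The set $W_0$ is nonempty and has pure dimension $N$.
\end{lemma}
\begin{proof}
The polynomial $f$ determines $C$ and $\varphi$ by normalization. The
images of the zeros and poles leave finitely many choices for the divisor
of $x$. That divisor and $\lambda_1(s)$ determine $x$. Thus the morphism
has finite fibers, and $W$ is irreducible of dimension $N+1$.

The automorphisms $[u:v:t:x]\mapsto[u:v:t/c:x]$, for $c\in\C^*$, extend to
$X$. They fix $A$ pointwise and preserve $S_0$ and $S_\infty$. Since
$\C^*$ is connected, they preserve $B$ and $\mathcal B$. The induced
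action on $\YY\times\AAA^1$ fixes $s$, dilates $\AAA^2$ by $c$, and sends
$f$ to $c^df(u/c,v/c)$. As $c\to0$, it contracts $\YY$ to the point
$o=(\prod(v-m_iu),0,\dots,0)$. The closed invariant set $W$ therefore
contains $\{o\}\times\AAA^1$. So $W_0$ is nonempty, and its dimension
follows from Krull's principal ideal theorem.
\end{proof}

Every point of $W_0$ is the limit of an \emph{arc}. By this we mean a
smooth connected pointed curve $(T,0)$ and a morphism
$T\setminus\{0\}\to\mathcal B$ whose composite with $\mathcal B\to W$
extends to $T$ and sends $0$ to the given point. An arc defines a family
of projective plane curves $\mathcal S\subset\PP^2\times T$, together with
$a+b$ sections contained in $\AAA^2\times T$.

\begin{lemma}\label{lem:lines}
At every point of $W_0$ one has $f=\prod_{i=1}^d(v-m_iu-c_i)$ for some
$c_i\in\C$.
\end{lemma}
\begin{proof}
Choose an arc with this limit. Every fiber of $\mathcal S$ meets $\ell$
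transversally at $p_1,\dots,p_d$. Hence $\mathcal S\to T$ is smooth along
$\{p_i\}\times T$, and a unique component $D_i$ of the central fiber
passes through $p_i$.

The family of curves over $T\setminus\{0\}$ is birational to
$\mathcal S$, so $x/u^e$ is a rational function on $\mathcal S$. The
sections given by the zeros and poles do not meet $\ell\times T$. Near
$(p_i,0)$, the divisor of $x/u^e$ is therefore a multiple of $D_i$. In
other words, $x/u^e$ is there a unit times a power of a uniformizer of
$T$. Restricting to $\{p_i\}\times T$ gives
\[
\ord_{D_i}(x/u^e)=\ord_0\lambda_i(s)=i\cdot\ord_0(s).
\]
Since $0<\ord_0(s)<\infty$, the $d$ components $D_i$ are distinct. The
central fiber has degree $d$, so each $D_i$ is a line.
\end{proof}

\begin{proposition}\label{prop:degeneration}
Every irreducible component $B$ of $V$ meets $V^\circ$, and $\Sigma_B$
reaches a diagram.
\end{proposition}
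\begin{proof}
Let $\YY_0\subset\YY$ be the set where $f=\prod(v-m_iu-c_i)$ and all $a+b$
points lie on the curve $f=0$. It is a finite union of affine spaces of
dimension $d+a+b=N$, one for each assignment of the points to the lines.
Lemma~\ref{lem:lines} gives $W_0\subset\YY_0$. By Lemma~\ref{lem:cone},
$W_0$ contains one of these affine spaces entirely. In particular, it
contains a point at which no three lines are concurrent and the $a+b$
points are distinct smooth points of the arrangement.

Choose an arc with this limit, and restrict it to a small disc with
coordinate $z$. Near a node of the central fiber, $\mathcal S$ has an
equation $\xi\eta=\tau(z)$. If $\tau$ is identically zero, normalization
separates the two branches. Otherwise $\mathcal S$ is normal there, and
the node is smoothed for $z\ne0$. The normalization of $\mathcal S$ is
thus a family of nodal curves whose fibers for $z\ne0$ are the curves of
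the arc. Its central fiber is connected of genus $g$, and is a partial
normalization of the arrangement. We obtain a map from the disc to $\MM$,
with central value $y$. The curves with $z\ne0$ lie in $B\cap V^\circ$.

The punctured disc is connected, so it maps into $\Sigma_B\cap\Sigma_w$
for one flow $w$. It remains to see that $w$ is admissible. Number the
components so that the image of $C_i$ passes through $p_i$, and choose the
necks away from $\ell$. In the notation of Lemma~\ref{lem:binomial},
$x_i/u^e$ is a unit near the point over $p_i$. Hence $|\rho_i/\lambda_i|$
is bounded above and away from zero as $z\to0$. For an edge $\eps$ from
$i$ to $j$ with $i<j$, equation \eqref{eq:binomial} and
$\lambda_j/\lambda_i\to0$ give $\tau_\eps^{w(\eps)}\to0$. Since
$\tau_\eps\to0$, this forces $w(\eps)>0$. Thus $w$ is admissible, and the
type of $(y,w)$ is a diagram.
\end{proof}

\section{Equivalence of diagrams}\label{sec:diagrams}
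We now prove that all diagrams are equivalent. Neighbors will always be
produced as follows. Choose a contractible edge $i\to j$. Redistribute
between $i$ and $j$ their zeros, their poles, and the ends of the other
edges at these vertices, keeping the weights and directions of those
edges. Then recompute the weight of $i\to j$ from \eqref{eq:balance}. The
contraction does not change, so the new graph is connected and acyclic. If
it is simple and the new weight is positive, it is a neighboring diagram.

\subsection{Reduction to chains}
A \emph{chain} is a diagram with vertices $1,\dots,d$ that contains the
edges $r\to r+1$ for $1\le r<d$.

\begin{lemma}\label{lem:chain}
Every diagram is equivalent to a chain.
\end{lemma}
\begin{proof}
Directed paths define a partial order on the vertices, whose covering
relations are the contractible edges. If this order is total, the diagram
is a chain. Otherwise, since the graph is connected, some vertex $i$ has
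two contractible edges leaving it or two entering it.

Suppose that $i\to j$ and $i\to k$ are contractible. Then $j$ and $k$ are
incomparable, hence not adjacent. Replace $i\to k$ by an edge $j\to k$ of
the same weight. The weight of $i\to j$ increases, so the result is a
neighbor. Its partial order strictly contains the old one. In the case of
edges $j\to i$ and $k\to i$, replace $k\to i$ by $k\to j$, with the same
effect. After finitely many steps the order is total.
\end{proof}

In a chain, we call the edges $(r,r+1)$ the \emph{spine}, and denote their
weights by $\sigma_r$. Put $\sigma_0=\sigma_d=0$. The other $g$ edges are
chords in the sense of the introduction. Summing \eqref{eq:balance} over
the first $r$ vertices turns it into the equivalent system
\begin{equation}\label{eq:cut}
\sigma_r+\sum_{\text{chords $\gamma$ crossing $r$}}w(\gamma)=f_r,
\qquad f_r:=er+\sum_{i\le r}(b_i-a_i)\qquad(1\le r<d).
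\end{equation}
Every spine edge is contractible. The following moves at $(r,r+1)$
therefore give neighboring chains, provided that the value of $\sigma_r$
recomputed from \eqref{eq:cut} is positive:
\begin{enumerate}[label=\textup{(M\arabic*)},leftmargin=3.5em]
\item move a zero or a pole between $r$ and $r+1$;
\item move one end of a chord between $r$ and $r+1$, if the result is a
chord that is not already present;
\item exchange the weights of two edges $(r,k)$ and $(r+1,k)$, or of two
edges $(h,r)$ and $(h,r+1)$. One of the two may be a spine edge.
\end{enumerate}

\subsection{Removal of weights}
Call an edge \emph{light} if its weight is $1$, and \emph{heavy}
otherwise. The \emph{length} of a chord $(i,k)$ is $k-i$.

\begin{lemma}\label{lem:weights}
Every chain is equivalent to a chain whose edges are all light.
\end{lemma}
\begin{proof}
By \eqref{eq:cut} there are finitely many chains. Among those in the given
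equivalence class, consider the ones that maximize
\[
\Phi=(\text{total length of the light chords})-\sum_{r=1}^{d-1}f_r.
\]
Choose one of these for which the total length of the heavy chords is
smallest. We establish two properties of this chain.

\smallskip
\emph{(a) If $(i,k)$ is a heavy chord, then $(i+1,k)$ and $(i,k-1)$ are
heavy edges.}

If $(i+1,k)$ were absent, it would be a chord, and (M2) would replace
$(i,k)$ by it. This increases $\sigma_i$, preserves $\Phi$, and shortens a
heavy chord. If $(i+1,k)$ were light, (M3) would exchange the two weights.
This also increases $\sigma_i$. It increases $\Phi$ by $1$ if $(i+1,k)$ is
a chord, and by $2$ if it is a spine edge. Both cases contradict our
choice. The argument for $(i,k-1)$ is symmetric.

By induction on the length, (a) implies that $\sigma_r\ge2$ whenever a
heavy chord crosses $r$. It therefore suffices to show that the spine is
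light. Let $\Delta(i)$ be the number of light chords starting at $i$ minus
the number of light chords ending at $i$.

\smallskip
\emph{(b) If $\sigma_r\ge2$, then $a_{r+1}=b_r=0$ and
$\Delta(r+1)\le\Delta(r)$.}

Moving a zero from $r+1$ to $r$, or a pole from $r$ to $r+1$, lowers both
$f_r$ and $\sigma_r$ by one. This would be allowed by (M1) and would
increase $\Phi$. Hence $a_{r+1}=b_r=0$.

Let $(r+1,k)$ be a light chord. If $(r,k)$ were absent, (M2) would replace
$(r+1,k)$ by $(r,k)$, lowering $\sigma_r$ by one and increasing $\Phi$. So
$(r,k)$ is present, and it is light by (a). Thus at least as many light
chords start at $r$ as at $r+1$. In the same way, a light chord $(h,r)$
forces a light chord $(h,r+1)$. Thus at least as many light chords end at
$r+1$ as at $r$. This proves (b).

\smallskip
Suppose that some spine edge is heavy. Choose $i<k$ such that
\[
\sigma_i,\dots,\sigma_{k-1}\ge2,\qquad \sigma_{i-1}\le1,\qquad
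\sigma_k\le1.
\]
No heavy chord ends at $i$, since it would cross $i-1$. Hence
$\outw(i)-\inw(i)\ge\Delta(i)+1$. By (b) we have $b_i=0$, so
\eqref{eq:balance} gives $\Delta(i)\le e-1$. Similarly no heavy chord
starts at $k$, so $\outw(k)-\inw(k)\le\Delta(k)-1$. Since $a_k=0$, this
gives $\Delta(k)\ge e+1$. But (b) gives $\Delta(k)\le\Delta(i)$, a
contradiction.
\end{proof}

\subsection{Feasible sets of chords}
For a set $E$ of chords, let $n_r(E)$ be the number of its elements that
cross $r$. Thus $E$ is feasible when $n_r(E)\le er+b-1$ for all $r$. A
feasible set $E$ of $g$ chords defines a chain $\theta(E)$ as follows. All
chords are light, all poles are at vertex $1$, all zeros are at vertex
$d$, and $\sigma_r=er+b-n_r(E)$.

In any chain with light chords, we can move the poles to $1$ and the zeros
to $d$ by (M1), since this only increases the spine weights. By
Lemmas~\ref{lem:chain} and~\ref{lem:weights}, every diagram is therefore
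equivalent to some $\theta(E)$.

We write $E\sim E'$ if $\theta(E)$ and $\theta(E')$ are equivalent. We
regard chords as intervals, and write $E-\gamma+\alpha$ for the set
obtained by replacing $\gamma$ with $\alpha$.

\begin{lemma}\label{lem:shorten}
Let $E$ be a feasible set of $g$ chords. If $\gamma\in E$, and
$\alpha\subset\gamma$ is a chord not in $E$, then $E-\gamma+\alpha$ is
feasible and $E\sim E-\gamma+\alpha$.
\end{lemma}
\begin{proof}
Shortening a chord preserves feasibility. We use induction on the
difference of the lengths of $\gamma$ and $\alpha$. When it is $1$, apply
(M2). Otherwise choose a chord $\gamma'$ strictly between $\alpha$ and
$\gamma$. If $\gamma'\notin E$, replace $\gamma$ by $\gamma'$ and then
$\gamma'$ by $\alpha$. If $\gamma'\in E$, replace $\gamma'$ by $\alpha$ and
then $\gamma$ by $\gamma'$.
\end{proof}

\begin{lemma}\label{lem:feasible}
Any two feasible sets of $g$ chords are equivalent.
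\end{lemma}
\begin{proof}
Order all chords by their right ends, breaking ties arbitrarily. List each
set of chords in increasing order, and compare the lists
lexicographically. Let $E_0$ be the first feasible set of size $g$, and
let $E$ be another. It suffices to find a feasible set $E'\sim E$ that
precedes $E$.

The first chord $\alpha=(h,l)$ that lies in just one of $E_0$ and $E$ lies
in $E_0$. Let $D\subset E_0\cap E$ be the set of elements of $E$ that
precede $\alpha$. All elements of the nonempty set $E\setminus D$ follow
$\alpha$. Choose $\beta=(i,k)\in E\setminus D$ with $i$ minimal. Then
$k\ge l$, so the chord $\gamma=(\min\{h,i\},k)$ contains both $\alpha$ and
$\beta$. We claim that
\begin{equation}\label{eq:room}
n_r(E)+1\le er+b-1\qquad\text{for }h\le r<i.
\end{equation}
For such $r$ the choice of $\beta$ gives $n_r(E)=n_r(D)$. If $r<l$, then
$\alpha$ crosses $r$, so $n_r(D)+1\le n_r(E_0)\le er+b-1$. If $r\ge l$,
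then $n_r(D)=0$, because the chords of $D$ end at or before $l$. In that
case $er+b-1\ge eh+b-1\ge n_h(E_0)\ge1$. This proves \eqref{eq:room}.

By \eqref{eq:room}, the bounds defining feasibility still hold when
$\beta$ is replaced by $\gamma$, with $\gamma$ counted twice if it was
already another element of $E$. Since $\alpha\subset\gamma$, the set
$E'=E-\beta+\alpha$ is feasible. It precedes $E$.

If $\gamma\notin E\setminus\{\beta\}$, then $E-\beta+\gamma$ is a feasible
set. Each of $E$ and $E'$ is equal to it or is obtained from it by
shortening $\gamma$. If $\gamma\in E\setminus\{\beta\}$, then shortening
$\gamma$ to $\alpha$ in $E$, and shortening $\gamma$ to $\beta$ in $E'$,
give the same set. In both cases Lemma~\ref{lem:shorten} yields
$E\sim E'$.
\end{proof}

Together, the lemmas of this section prove the following statement.

\begin{proposition}\label{prop:diagrams}
Diagrams exist if and only if $g\le G_{e,b}(d)$. In that case they are all
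equivalent, and one of them is a chain with all weights equal to $1$.\qed
\end{proposition}

\section{The principal component}\label{sec:principal}
It remains to construct a curve of $V$ from a diagram.

\begin{proposition}\label{prop:existence}
If $g\le G_{e,b}(d)$, then $V$ is nonempty.
\end{proposition}
\begin{proof}
Take a chain, and a pair $(y,w)$ of that type built from general lines and
general marked points. Choose the necks so small that their images avoid
$\ell$ and the other nodes of the arrangement. Let $y'\in\Sigma_w$ be
close to $y$, and let $x$ be a section with divisor $Z-P$ on its curve
$C'$.

The map $(\varphi,x):C'\to X$ is an immersion, because $\varphi$ is. Two
points with the same image under $\varphi$ lie near the crossing of two
lines $i<j$ that are not joined by an edge. There $x_i$ and $x_j$ are
units. Up to factors bounded above and away from zero, the ratio of the
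two values of $x$ is thus $\rho_j/\rho_i$. By \eqref{eq:toric} this is a
product of positive powers of the $\tau_\eps$ along the spine, so it tends
to zero as $y'\to y$. Hence $(\varphi,x)$ is an embedding for $y'$ near
$y$.

The image meets $A$ transversally at points $[1:m_i:0:\lambda_i]$. The
$m_i$ are holomorphic functions on $U$. Their differentials are
independent on the locus $\tau=0$, where the lines move freely. We may
therefore choose the coordinates $(\tau,z)$ in \eqref{eq:toric} so that
the $m_i$ are among the $z$. The pairs $(y',x)$ are then locally
parametrized by $z$ and $\log\rho_1,\dots,\log\rho_d$. Moreover
$\lambda_i=\rho_i\,u_i(\tau,z)$ for holomorphic units $u_i$ on $U$. Each
$\log\tau_\eps$ is an affine function of the $\log\rho_j$, so
\[
\frac{\partial\log\lambda_i}{\partial\log\rho_j}
=\delta_{ij}+O\bigl(\max_\eps|\tau_\eps|\bigr).
\]
The map $(y',x)\mapsto(m,\lambda)$ is therefore a submersion for $y'$ near
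$y$. Its differential factors through $H^0(N_{C'})\to N_{C'}|_{C'\cap A}$,
and Lemma~\ref{lem:evaluation} gives $[C']\in V$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Smoothness and the dimension were obtained in \eqref{eq:dimV}. The
criterion for nonemptiness follows from
Propositions~\ref{prop:degeneration}, \ref{prop:diagrams}
and~\ref{prop:existence}.

Let $B$ and $B'$ be irreducible components of $V$. By
Proposition~\ref{prop:degeneration}, each of $\Sigma_B$ and $\Sigma_{B'}$
reaches a diagram. By Propositions~\ref{prop:diagrams}
and~\ref{prop:transport}, both reach the same diagram with all weights
$1$, and hence $\Sigma_B=\Sigma_{B'}$. Now \eqref{eq:injective} gives
$B=B'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
Take $e=1$ and $b=0$. Then $X$ is the blow-up of $\PP^3$ at a point, with
exceptional divisor $S_\infty$. An irreducible curve with
$C\cdot S_\infty=0$ is disjoint from $S_\infty$, and satisfies
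$\OO_C(A)=\OO_C(1)$. Thus $V$ is the open subset of $V_{d,g}$ of curves
that miss the point. It meets every component, since the components are
invariant under $\mathrm{PGL}_4$. By Theorem~\ref{thm:B}, it only remains
to prove that $G_{1,0}(d)=G(d)$.

If $V_{d,g}$ is nonempty, it contains a curve $C$ with a plane section
consisting of $d$ general points. Restriction to these points gives
\[
h^0(\OO_C(j))-h^0(\OO_C(j-1))\ge\min\Bigl\{d,\binom{j+2}2\Bigr\}
\qquad(j\ge1).
\]
Summing and applying Riemann--Roch yields $g\le G(d)$. Hence
$G_{1,0}(d)\le G(d)$.

For the reverse inequality, define $s(k)$ for $k\ge1$ by
$\binom{s(k)+1}2<k\le\binom{s(k)+2}2$. Join positive integers $i<k$ when
$k-s(k)\le i$. The vertex $i$ then has $s(i)$ smaller neighbors. The
function $k-s(k)$ is nondecreasing, and
\[
s(i+s(i)+1)=s(i+s(i)+2)=s(i)+1.
\]
So the larger neighbors of $i$ are $i+1,\dots,i+s(i)+1$, and they
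outnumber the smaller ones by one. It follows that exactly $r$ edges join
$\{1,\dots,r\}$ to its complement. One of these is $(r,r+1)$. The edges of
length at least $2$ inside $\{1,\dots,d\}$ thus form a feasible set, of
size $\sum_{k=2}^d(s(k)-1)=G(d)$.
\end{proof}

\begin{corollary}\label{cor:quadric}
The locus in $H_{d,g}$ where $H^0(N_C(-2))=0$ is irreducible or empty. Let
$Q$ be a smooth quadric and $R\subset Q$ a general set of $2d$ points.
Then there are finitely many $[C]\in H_{d,g}$ with $C\cap Q=R$. If there
are any, monodromy in $R$ permutes them transitively.
\end{corollary}
\begin{proof}
Since $\chi(N_C(-2))=0$, the locus is also defined by $H^1(N_C(-2))=0$. It
is therefore open in $V_{d,g}$. By Lemma~\ref{lem:evaluation} and the
remark after it, the locus contains every curve with $C\cap Q=R$. Its open
subset of curves transversal to $Q$ is irreducible and \'etale over
$\Sym^{2d}Q$, as both have dimension $4d$.
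\end{proof}

\begin{example}\label{ex:sharp}
The scheme $H_{9,10}$ contains the classical families of complete
intersections of two cubics and of curves of type $(3,6)$ on a smooth
quadric $Q$. In the first case $N_C=\OO_C(3)^{\oplus2}$ and
$\omega_C=\OO_C(2)$. In the second, $N_C$ is an extension of $\OO_C(2)$ by
$\omega_C(2)$, and $H^1(\OO_C(2))=H^2(\OO_Q(-1,-4))=0$. Thus $H^1(N_C)=0$
in both cases. The families are disjoint and both have dimension $36=4d$,
so they give two different components. Irreducibility therefore fails for
the locus $H^1(N_C)=0$.
\end{example}

\section{Serre families on \texorpdfstring{$\PP^1$}{P1}-bundles}
\label{sec:serre}
Fix $n$ with $2nd>a=ed+b$; in particular $2n\ge e+1$. Polarizations as in
Theorem~\ref{thm:C} exist. Indeed, for $L=\zeta+cA$ with $c>0$, the ratio
$\zeta L^2/AL^2=(e+c)^2/(e+2c)$ takes every value greater than $e$. For
$[C]\in V$ put
\[
M=\OO_X(nA),\qquad J=\II_C(\zeta-nA).
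\]
The next two arguments follow \cite[\S\S3--5]{Sun}, with
Theorem~\ref{thm:B} supplying the irreducible family of curves.

\begin{lemma}\label{lem:serre}
The groups $\Ext^i(J,M)$ vanish for $i\ne1$, and
$\dim\Ext^1(J,M)=g-1+(2n+3)d+b$. The middle term $F$ of a nonsplit
extension is reflexive and $L$-slope stable. It satisfies
$h^0(F(-nA))=1$ and $h^1(F(-nA))=0$.
\end{lemma}
\begin{proof}
The sheaf $\mathcal Hom(J,M)=\OO_X(2nA-\zeta)$ has degree $-1$ on the
fibers of $\pi$, so it has no cohomology. The only other nonzero local Ext
sheaf is $\mathcal Ext^1(J,M)=(\det N_C)(2nA-\zeta)$. This is a line
bundle on $C$ of degree $2g-2+(2n+3)d+b>2g-2$. The local-to-global
spectral sequence and Riemann--Roch give the first assertion. A nonzero
class generates this line bundle away from finitely many points, so $F$ is
reflexive by the local criterion in the Hartshorne--Serre correspondence
\cite[proof of Theorem~4.1]{Hartshorne}.

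For stability it suffices to test line bundles $M'\subset F$. If $M'\to J$
is zero, then $M'L^2\le nAL^2<\frac12\zeta L^2$. Otherwise
$M'=\OO_X(\zeta-nA-D)$ for an effective divisor $D$ containing $C$. The
class of $D$ is a nonzero combination of $A$ and $S_\infty$ with
nonnegative integer coefficients. Since $S_\infty L^2>(2n-e)AL^2\ge AL^2$,
we have $DL^2\ge AL^2$. Hence
$M'L^2\le\zeta L^2-(n+1)AL^2<\frac12\zeta L^2$.

Finally, $\pi_*\OO_X(\zeta-2nA)=\OO(-2n)\oplus\OO(e-2n)$ has no $H^0$ or
$H^1$, and $\OO_C(\zeta-2nA)$ has negative degree $a-2nd$. Thus
$H^i(J(-nA))=0$ for $i=0,1$. Together with $H^1(\OO_X)=0$, this gives the
last assertion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:C}]
By Lemma~\ref{lem:serre} and base change, the extension spaces form a
vector bundle on $V$. Its bundle of lines $\mathcal T$ carries a flat
family of stable sheaves. By Theorem~\ref{thm:B}, $\mathcal T$ is
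irreducible, and
\[
\dim\mathcal T=h^0(N_C)+\dim\Ext^1(J,M)-1=(2n+e+6)d+3b+g-2.
\]
Since $h^0(F(-nA))=1$, the sheaf $F$ determines the subsheaf $M$. It thus
determines $C$, and the extension class up to a scalar. The map from
$\mathcal T$ to the moduli space is therefore injective on points.

The map $\Hom(F,F)\to\Hom(M,F)=\C$ is surjective and $\Ext^1(M,F)=0$.
Hence $\Ext^1(F,F)\simeq\Ext^1(J,F)$. There is also an exact sequence
\[
0\to\Hom(J,J)=\C\to\Ext^1(J,M)\to\Ext^1(J,F)\to\Ext^1(J,J).
\]
Its last term injects into $H^0(\mathcal Ext^1(J,J))=H^0(N_C)$, because
$H^1(\OO_X)=0$. Thus $\dim\Ext^1(F,F)\le\dim\mathcal T$.

The group $\Ext^1(F,F)$ is the tangent space of the moduli space at $[F]$
\cite{HL}, and $[F]$ lies on the irreducible image of $\mathcal T$, which
has dimension $\dim\mathcal T$. So the moduli space is smooth at $[F]$,
and the closure of that image is its only component through $[F]$.
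\end{proof}

\end{document}
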